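# Strata of the pants graph are not totally geodesic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aramayona, Parlier and Shackleton conjectured in 2006 that the pants graph of a subsurface is totally geodesic in the pants graph of the ambient surface. We disprove this conjecture and show that it fails by an unbounded factor. If a subsurface of large genus $h$ carries at most a fixed fraction, less than one, of the ambient genus, then its pants graph is distorted by a factor of at least $c\log h$. On a closed surface of large genus, no curve has a totally geodesic stratum. Consequently, every pants graph of large genus has two vertices joined by infinitely many geodesics.

## 1. Introduction

Let $S$ be a compact, connected, orientable surface. The *pants graph* $\mathcal P(S)$ has the pants decompositions of $S$ as vertices and the elementary moves as edges. Write $d$ or $d_S$ for its path metric. For a multicurve $Q$, the *stratum* $\mathcal P_Q$ is the subgraph spanned by the decompositions containing $Q$, and $d_Q$ is its intrinsic path metric. The *pieces* of $Q$ are the components of $S$ cut along $Q$. The stratum is *convex* if $d_Q=d$ on it. It is *totally geodesic* if it contains every geodesic between any two of its vertices.

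Brock [B1] proved that $\mathcal P(S)$ is quasi-isometric to Teichmüller space with the Weil–Petersson metric. Wolpert [W] proved that the strata of the Weil–Petersson completion are totally geodesic. These results motivated the following conjecture.

**Conjecture** (Aramayona–Parlier–Shackleton [APS1]). *The image of every simplicial embedding between pants graphs is totally geodesic.*

By Aramayona's classification of such embeddings [A], this amounts to saying that every stratum is totally geodesic; see [TZ].

### Previous results

The conjecture is known in the following cases.

- Strata that are Farey graphs [APS1].
- Strata that are products of Farey graphs, that is, where every piece has complexity at most one. This is due to Taylor and Zupan [TZ], with special cases in [APS2] and [E].
- Strata of connected subsurfaces having the same genus as $S$. This is due to Aramayona, Lecuire, Parlier and Shackleton [ALPS], who also settle the six-holed sphere.

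Lecuire observed that the conjecture is equivalent to the finiteness of the set of geodesics between any two vertices [ALPS]. The analogous statement for flip graphs is a theorem of Disarlo and Parlier [DP]. We know of no earlier counterexample to the conjecture.

### New results

Define the *distortion* of $\mathcal P_Q$ as the infimum of the numbers $K$ for which there is a $C$ with $d_Q\le Kd+C$ on $\mathcal P_Q$. A convex stratum has distortion at most $1$.

We also treat a family of variants. For $1\le p\le\infty$, let $d^{(p)}$ and $d_Q^{(p)}$ be the metrics obtained by allowing any $m$ disjoint elementary moves to be made at once, at cost $m^{1/p}$. Then $d^{(1)}=d$, while $p=2$ and $p=\infty$ give the cubical and diagonal pants graphs studied in [ALPS].

**Theorem A.** *For every $\varepsilon>0$ there are $c>0$ and $h_0$ with the following property. Let $S$ have genus $G$, and let $Q$ have a piece of genus $h$, where $h_0\le h\le(1-\varepsilon)G$. Then $\mathcal P_Q$ has distortion at least $c\log h$. The same bound holds in every metric $d^{(p)}$.*

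For example, the pants graph of a genus $h$ surface with one boundary component embeds in that of the closed surface of genus $2h$ with distortion at least $c\log h$. So the conjecture fails for connected subsurfaces. It remains false if one allows any universal multiplicative error together with an additive error depending on the surfaces.

For total geodesicity on closed surfaces, no upper bound on the genus of the piece is needed.

**Theorem B.** *There is a constant $g_0$ with the following property. If a nonempty multicurve $Q$ has a piece of genus at least $g_0$ that contains $\partial S$, then $\mathcal P_Q$ is not totally geodesic.*

Thus on a closed surface all pieces of a proper totally geodesic stratum have bounded genus. This is a partial converse to the Taylor–Zupan theorem.

**Corollary C.**

1. *If $S$ is closed of genus at least $2g_0$, then no curve on $S$ has a totally geodesic stratum.*
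2. *If $S$ has genus greater than $g_0$ and any number of boundary components, then some two vertices of $\mathcal P(S)$ are joined by infinitely many geodesics.*
3. *For infinitely many closed surfaces, the stratum of a nonseparating curve is not even convex.*

The proof also bears on Brock's theorem [B2] that the pants translation length of a pseudo-Anosov map is comparable to the volume of its mapping torus, with constants depending on the surface. See [ATW] for effective versions.

**Theorem D.** *There is $c>0$ such that, for every large $g$, the once-punctured surface of genus $g$ has a pseudo-Anosov map $\phi$ whose mapping torus $M_\phi$ covers the figure-eight knot complement and satisfies*
$$\lim_{k\to\infty}\frac{d(P,\phi^kP)}{k}\ \ge\ c\,(\log g)\operatorname{vol}(M_\phi).$$
*Moreover, $d(P,\phi^kP)\ge c\,(g\log g)\log i(P,\phi^kP)$ for every $P$ and all large $k$.*

Lackenby and Yazdi [LY] proved that $d(P,P')=O(|\chi|^2)\log i(P,P')$, and showed that the coefficient must have order at least $|\chi|/\log|\chi|$. Theorem D raises this lower bound to $|\chi|\log|\chi|$.

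### Outline and sources

A triangulation of a subsurface $F$ doubles to a pants decomposition, and a flip doubles to an elementary move. So if $S$ has room for a mirror copy of $F$, flips in $F$ can be performed at unit cost. A commutator cancels the effect on the mirror copy.

Without that room, we show that a flip can cost on the order of $\log g$ elementary moves on average, where $g$ is the genus of $F$. Up to exponential factors, $F$ has $g^{2g}$ types of triangulations, whereas a closed surface of genus $h$ has only $h^h$ types of pants decompositions. We show that a pants path which moves past a triangulation almost determines it. An expansion argument shows that the path can be moving past only boundedly many triangulations at a time, so the costs add up.

The gap between these two counts was exploited, for a different purpose, by Guth, Parlier and Young [GPY]. Our encoding of sequences of moves is the method of Sleator, Tarjan and Thurston [STT]. The idea of saving moves by doing two jobs at once occurs in the work of Li, Tromp and Zhang [LTZ] on phylogenetic trees. Our use of flat geodesics and layered triangulations is in the spirit of Minsky and Taylor [MT].

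## 2. The examples

Let $n=2g-1$ and $\mathbb T=\mathbb R^2/\mathbb Z^2$. Let $\mathcal O_n$ be the finite set of isomorphism classes of degree $n$ covers $X\to\mathbb T$ that are branched only over $0$ and in which $0$ has a single preimage $o$. Each such $X$ is a flat surface of genus $g$. A *saddle connection* is a straight segment from $o$ to $o$ whose interior misses $o$. It is a loop, so once oriented it has a class in $H_1(X;\mathbb Q)$. The group $GL_2(\mathbb Z)$ permutes $\mathcal O_n$ by postcomposition.

Let $F$ be the compact surface of genus $g$ with one boundary component whose interior is $X\setminus\{o\}$.

**Triangulations.** Put
$$M=\begin{pmatrix}0&1\\1&1\end{pmatrix},\qquad v_i=M^i\binom10\quad(i\in\mathbb Z),\qquad \lambda=\frac{1+\sqrt5}2 .$$
Then $v_{i+1}=v_i+v_{i-1}$. The $n$ saddle connections of $X$ parallel to $v_i$ are the *edges of class $i$*. The edges of classes $i-1,i,i+1$ form a triangulation $\tau_i$ of $X$, with $3n$ edges and $2n$ triangles. Each triangle has one side of each class. Flipping the $n$ edges of class $i-1$ turns $\tau_i$ into $\tau_{i+1}$.

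The two triangles adjacent to an edge $e$ of $\tau_i$ form a parallelogram $\square_e$. Its two pairs of opposite sides have different classes. We call the sides of larger class *upper* and the other two *lower*.

**Mapping classes.** Given $X\in\mathcal O_n$, choose an even $N>0$ and an integer $q>0$ such that $M^N$ and $B=\left(\begin{smallmatrix}1&q\\0&1\end{smallmatrix}\right)$ both fix the class of $X$. These matrices lift to affine homeomorphisms of $X$. Represent the lifts by homeomorphisms $\phi$ and $\psi$ of $F$, respectively, that fix $\partial F$ pointwise. Note that $\phi\tau_i=\tau_{i+N}$. Whenever $F$ is embedded in another surface, we extend $\phi$ and $\psi$ by the identity.

All our results follow from the next two propositions. Throughout, $O(1)$ denotes a quantity bounded independently of $k\ge0$. The bound may depend on all the other data.

**Proposition 1 (shortcut).** *Let $X\in\mathcal O_n$, and embed $F$ in the interior of a surface $S$ of genus greater than $2g$. For every $P\in\mathcal P(S)$ and every $p$,*
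$$d^{(p)}(\phi^kP,\psi\phi^kP)\le 2kN\,(n^{1/p}+1)+O(1).$$

**Proposition 2 (obstruction).** *For every $0<\varepsilon\le\frac12$ there is $c_0>0$ such that, for all sufficiently large odd $n$, some $X\in\mathcal O_n$ has the following property. Embed $F$ in a closed surface $R$ of genus $h$, where $g<h\le(1-\varepsilon)n$. Then, for every $P\in\mathcal P(R)$, both $d_R(\phi^kP,P)$ and $d_R(\phi^kP,\psi\phi^kP)$ are at least*
$$c_0\,kN\,n\log n-O(1).$$

## 3. The shortcut

We prove Proposition 1. Write $\partial F$ as a union of two arcs $I$ and $J$ with disjoint interiors. Let $W=F\cup_I\bar F$ be the double of $F$ along $I$. It has genus $2g$ and one boundary component. The embedding of $F$ extends to an embedding of $W$ in the interior of $S$ with $\partial W$ essential and nonperipheral. Fix a pants decomposition of the complement of $W$.

A *based triangulation* is an isotopy class of triangulations of $F/I$ whose only vertex is the point $I$. The arc $J$ is one of its edges. Realize the other edges as disjoint arcs in $F$ with endpoints on $I$. They cut $F$ into hexagons, and each hexagon doubles to a pair of pants. So a based triangulation $\rho$ determines a pants decomposition $D(\rho)$ of $S$, consisting of the doubled arcs, $\partial W$, and the fixed curves outside $W$.

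A flip of $\rho$ takes place in a region that doubles to a four-holed sphere. The two diagonals cross once, so their doubles cross twice. Hence a flip changes $D(\rho)$ by one elementary move. Flips in quadrilaterals with disjoint interiors give disjoint moves.

Now collapse $J$ as well. The triangle containing $J$ becomes a bigon, which we collapse to an edge. We obtain a triangulation of $X$ with a distinguished end of an edge, called the *root*. Conversely, a triangulation of $X$ with vertex $o$, together with a root, determines a based triangulation up to a power of the Dehn twist $T$ about $\partial F$.

Flipping an interior side of the triangle containing $J$ leaves the underlying triangulation of $X$ unchanged. It moves the root to a neighbouring edge-end at $o$. In $\tau_i$, neighbouring edge-ends have different classes.

Suppose $\rho$ lies over $\tau_i$. After at most one flip, the root does not have class $i-1$. We can then flip the $n$ edges of class $i-1$ simultaneously, and obtain a based triangulation over $\tau_{i+1}$. The total cost in $d^{(p)}$ is at most $n^{1/p}+1$.

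Start from a fixed $\rho_0$ over $\tau_0$ and do this $kN$ times. We reach a based triangulation over $\tau_{kN}=\phi^k\tau_0$. It has the form $\phi^kT^m\rho'$, where $m\in\mathbb Z$ and $\rho'$ belongs to a fixed finite list, with one entry for each root of $\tau_0$.

Let $\bar\phi$ and $\bar T$ be the mirror images of $\phi$ and $T$, supported on $\bar F$, and put $\Phi=\phi\bar\phi$. We have shown that
$$d^{(p)}\big(D(\rho_0),\ \Phi^k(T\bar T)^mD(\rho')\big)\le kN(n^{1/p}+1).$$
Changing $P$ alters the distance in Proposition 1 by $O(1)$, so we may assume that $P$ contains $\partial F$ and $\partial\bar F$. Then $T\bar T$ fixes $P$, and therefore
$$d^{(p)}(P,\Phi^kP)\le kN(n^{1/p}+1)+O(1).$$
Finally, $\bar\phi^k$ is an isometry that commutes with $\phi$ and $\psi$. Hence
$$d^{(p)}(\phi^kP,\psi\phi^kP)=d^{(p)}(\Phi^kP,\psi\Phi^kP)\le 2\,d^{(p)}(P,\Phi^kP)+d^{(p)}(P,\psi P).$$
This proves Proposition 1. ∎

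## 4. Choosing the flat surface

Sections 4–6 prove Proposition 2. Fix $0<\varepsilon\le\frac12$ and put $\delta=\varepsilon/24$. The constants $c_1$, $\eta$ and $r$ below depend only on $\varepsilon$.

### 4.1. Dual graphs

Let $\Gamma_i(X)$ be the cubic graph dual to $\tau_i$. Colour its edges $-1,0,1$ according to their class minus $i$. Call the two triangles of $\mathbb T$ lying under $\tau_0$ positive and negative. Transporting these signs by $M^i$ gives each vertex of $\Gamma_i(X)$ a sign.

With these decorations, $\Gamma_i(X)\cong\Gamma_0(M^{-i}X)$. Moreover, $\Gamma_0(X)$ determines $X$, because it is the restriction of the cover to a spine of $\mathbb T\setminus\{0\}$.

After numbering the sheets, $\Gamma_0(X)$ has vertices $x^\pm$ for $1\le x\le n$. Its edges join $x^+$ to $x^-$, $a(x)^-$ and $b(x)^-$, for some permutations $a$ and $b$. The condition that $0$ has one preimage says that $[a,b]$ is an $n$-cycle.

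By Frobenius's formula, the number of pairs with a given commutator $z$ is $n!\sum_\chi\chi(z)/\chi(1)$, summed over the irreducible characters. For an $n$-cycle only the hook characters contribute. Since $n$ is odd, the number of pairs whose commutator is an $n$-cycle is therefore
$$(n-1)!\,n!\sum_{j=0}^{n-1}(-1)^j\binom{n-1}{j}^{-1}=\frac{2\,(n!)^2}{n+1}.$$
A connected cover has at most $n$ automorphisms, so each element of $\mathcal O_n$ corresponds to between $(n-1)!$ and $n!$ pairs. In particular,
$$|\mathcal O_n|\ge (n-1)!.\tag{1}$$

### 4.2. A token game

The game of genus $h$ has $2h-2$ *nodes*. Each node has three edge sockets and two token sockets. There are $6h-6$ half-edges, matched once and for all in pairs called edges, and there are $4h-4$ tokens. A *state* places the half-edges bijectively in the edge sockets and the tokens bijectively in the token sockets. It thus describes a cubic multigraph with two tokens at each node.

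A *move* selects an edge whose halves lie at two distinct nodes. It then permutes the contents of the ten sockets at these nodes, in any way that produces a state. We say that the four tokens at these nodes *meet* one another.

A *play* of length $L$ consists of an initial state with connected multigraph, followed by $L$ moves. Its *meeting graph* is the simple graph on the tokens in which two tokens are adjacent if they meet during the play. This graph has at most $6L$ edges.

**Lemma 3.** *There is an absolute constant $C$ such that plays of genus $h$ and length at most $L$ produce at most $h^hC^{h+L}$ isomorphism types of meeting graphs.*

*Proof.* Up to renaming, the initial state is determined by its multigraph. Cutting the $h$ edges outside a spanning tree gives a trivalent tree with $2h$ leaves. There are at most $4^{2h}$ such trees, and at most $(2h)^h$ pairings of the leaves. So it suffices to consider at most $(32h)^h$ initial states. Fix one, and number its nodes and sockets.

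For each node, list in order the moves that involve it, recording only two things about each move:

- which of this node's three edge sockets holds the selected edge;
- the permutation of the ten sockets, with the sockets of the lower-numbered node listed first.

The identity of the other node is not recorded. The lists have total length at most $2L$, so there are at most $2^{2L+2h}(3\cdot10!)^{2L}$ systems of lists.

We claim that the lists determine the meeting graph. Consider two plays with the same initial state and the same lists. Suppose the first play begins with a move at nodes $x,y$. In the second play, consider the earliest move involving $x$ or $y$. Until that move, the contents of both nodes are unchanged. The first entry of the relevant list therefore shows that it selects the same edge, joining $x$ to $y$, and applies the same permutation.

All earlier moves in the second play involve other nodes. So this move can be brought to the front without changing the lists or the meetings. The claim follows by induction on the length, and the lemma follows. ∎

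Let $c_1>0$ be a constant, to be chosen in the next lemma. Call a dual graph $\Gamma$ *easy* if there exist

- a play of genus at most $(1-\varepsilon)n$ and length at most $c_1n\log n$, and
- an injection from the vertices of $\Gamma$ to the tokens,

such that the endpoints of all but at most $6\delta n$ edges of $\Gamma$ meet. Otherwise call $\Gamma$ *hard*.

**Lemma 4.** *For a suitable $c_1>0$, the proportion of $X\in\mathcal O_n$ for which $\Gamma_0(X)$ is easy tends to $0$ as $n\to\infty$.*

*Proof.* Put $L=\lfloor c_1n\log n\rfloor$. An easy decorated graph is specified by the following data.

- The genus $h$ and the meeting graph.
- For each token, whether it is a positive vertex, a negative vertex or unused. This gives at most $3^{4h}$ choices.
- For each edge of the meeting graph, the set of colours of the edges of $\Gamma$ with the same endpoints. This gives at most $8^{6L}$ choices.
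- For each positive vertex and each colour still missing there, the other endpoint of that edge. This gives at most $n^{6\delta n}$ choices.

By Lemma 3, the number of easy graphs is at most $n^{(1-\varepsilon+6\delta)n}C_1^{\,n+L}$ for an absolute constant $C_1>1$. Take $c_1=\varepsilon/(4\log C_1)$. The bound is then at most $n^{(1-\varepsilon/2)n}C_1^n$, which is $o((n-1)!)$. Now use (1). ∎

### 4.3. Expansion

Let $H(x)=-x\log x-(1-x)\log(1-x)$, and choose $0<\eta<\delta$ with $2H(\eta)<H(\delta/2)$. Say that a dual graph *expands* if every vertex set $U$ with $\delta\le |U|/(2n)\le1-\delta$ is joined to its complement by at least $\eta n$ edges.

**Lemma 5.** *The proportion of $X\in\mathcal O_n$ for which $\Gamma_0(X)$ does not expand tends to $0$.*

*Proof.* Suppose $U$ violates the condition, and put $A^\pm=\{x:x^\pm\in U\}$. Then
$$|A^+\triangle A^-|+|aA^+\triangle A^-|+|bA^+\triangle A^-|<\eta n.$$
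So the set $A=A^+$ satisfies
$$\delta/2\le|A|/n\le1-\delta/2,\qquad |aA\triangle A|<\eta n,\qquad |bA\triangle A|<\eta n.$$
Let $a,b$ be independent uniformly random permutations. A fixed set of size $m$ satisfies the last two inequalities with probability at most $\big(e^{nH(\eta)}/\binom nm\big)^2$. Since $\binom nm\ge e^{nH(m/n)}/(n+1)$, the probability that some such $A$ exists is at most
$$p_n=(n+1)^2e^{n(2H(\eta)-H(\delta/2))}.$$
Hence at most $p_n(n!)^2/(n-1)!$ elements of $\mathcal O_n$ fail to expand. By (1), their proportion is at most $n^2p_n$, which tends to $0$. ∎

Fix an integer $r>4+6/\eta$. Call an index $i$ *good* for $X$ if $\Gamma_i(X)$ is hard and $\Gamma_j(X)$ expands whenever $|j-i|\le r$.

Since $M$ permutes $\mathcal O_n$, Lemmas 4 and 5 show that, for large $n$, the index $0$ is good for at least half of all $X$. The same is then true within some orbit of $M$. Also, $i$ is good for $X$ exactly when $0$ is good for $M^{-i}X$.

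**Fix $X$ in such an orbit.** Since $N$ is a multiple of the length of the orbit,
$$\text{at least half of any $N$ consecutive indices are good.}\tag{2}$$

## 5. Saddle connections cross almost every parallelogram

For $w\in\mathbb R^2$, the numbers $y_i(w)=\det(v_i,w)$ satisfy the Fibonacci recurrence. Hence
$$y_i(w)=\alpha_+(w)\lambda^i+\alpha_-(w)(-\lambda)^{-i},$$
where $\alpha_\pm$ are linear forms whose kernels are the two eigenlines of $M$. These lines have irrational slopes. Away from them, define the *height*
$$t(w)=\tfrac12\log_\lambda|\alpha_-(w)/\alpha_+(w)|.$$
This is a continuous function of the direction of $w$. Since $y_i(Mw)=-y_{i-1}(w)$, we have
$$t(Mw)=t(w)+1.\tag{3}$$
The numbers $y_i(w)$ are nonzero and of constant sign for $i>t(w)$. They are nonzero and alternate in sign for $i<t(w)$. The height of a saddle connection is the height of its direction, which is rational.

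**Lemma 6.** *Let $i$ be good, and let $\Sigma$ be a set of at least $n/4$ saddle connections that are linearly independent in $H_1(X;\mathbb Q)$.*

*(a) Suppose all members of $\Sigma$ have height at most $i-r$. Then, for all but at most $3\delta n$ edges $e$ of $\tau_i$, some member of $\Sigma$ runs across $\square_e$ between the interiors of its upper sides.*

*(b) If all members have height at least $i+r$, the same holds for the lower sides.*

*Proof.* (a) Let $j\ge i-r+2$, and let $w$ be the direction of a member of $\Sigma$. Then
$$|y_{j+1}(w)|=|y_j(w)|+|y_{j-1}(w)|,$$
and all three terms are positive. Up to a common factor, they are the widths, measured transversely to $w$, of the sides of a triangle of $\tau_j$. Consequently:

$(*)$ *Every maximal segment of direction $w$ through the interior of a triangle of $\tau_j$ has an endpoint in the interior of the side of class $j+1$.*

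For each $l$, let $E_l$ be the set of edges of class $l$ whose interiors are crossed transversely by a member of $\Sigma$, and put $e_l=|E_l|\le n$. Let $U_j$ be the set of triangles of $\tau_j$ with a side in $E_{j+1}$. Then $|U_j|=2e_{j+1}$. By $(*)$, every triangle whose interior meets $\Sigma$ belongs to $U_j$.

Each member of $\Sigma$ is therefore homologous to a combination of sides of triangles in $U_j$. These sides span a space of dimension at most $2|U_j|$. Hence
$$e_{j+1}\ge n/16\ge\delta n.\tag{4}$$
Both triangles adjacent to an edge of $E_{j-1}\cup E_j\cup E_{j+1}$ lie in $U_j$. Counting sides of class $j$ gives $e_j\le e_{j+1}$. Counting sides of classes $j-1$ and $j$ shows that the number of edges of $\Gamma_j$ leaving $U_j$ is at most
$$4e_{j+1}-2e_j-2e_{j-1}=(4e_{j+1}+2e_j)-(4e_j+2e_{j-1}).\tag{5}$$

Suppose that $e_{i-2}\le(1-\delta)n$. By monotonicity, (4) and expansion, the quantity (5) is at least $\eta n$ for each of the $r-4$ indices $j$ with $i-r+2\le j\le i-3$. But its sum over these indices telescopes to at most $6n$. This contradicts the choice of $r$. Therefore
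$$e_i\ge e_{i-1}\ge e_{i-2}>(1-\delta)n.$$

If $e\in E_{i-1}\cup E_i$, then $(*)$ for $\tau_i$ shows that a segment crossing $e$ joins the two sides of $\square_e$ of class $i+1$. These are its upper sides.

If $e$ has class $i+1$, then the other diagonal of $\square_e$ has class $i-2$. This gives a bijection between the edges of these two classes. When the other diagonal lies in $E_{i-2}$, statement $(*)$ for $\tau_{i-1}$ gives a segment joining the sides of class $i$, which are the upper sides. So there are at most $\delta n$ exceptions in each of the three classes.

(b) For $j\le i+r-2$ we have $|y_{j-1}(w)|=|y_j(w)|+|y_{j+1}(w)|$, with all terms positive. The same argument applies with the order of the indices reversed. ∎

## 6. The lower bound

Let $F\subset R$ be as in Proposition 2. Fix a hyperbolic metric on $R$ in which $\partial F$ is geodesic, and represent curves by geodesics. Let $\widetilde F\subset\mathbb H^2$ be a component of the preimage of $F$.

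### 6.1. The height of a pants decomposition

Let $\widehat X$ be the metric completion of the universal cover of the flat surface $X\setminus\{o\}$. It is a simply connected square complex whose vertex links are lines, so it is CAT(0) [BH]. Its vertices correspond to the boundary lines of $\widetilde F$.

Let $P$ be a pants decomposition of $R$. Each component of $P\cap F$, other than $\partial F$ itself, has a *flat representative*, defined as follows.

- A lift of an arc joins two distinct boundary lines of $\widetilde F$. Take the geodesic of $\widehat X$ between the corresponding vertices.
- For a closed curve, take an axis in $\widehat X$ of the corresponding deck transformation. If the axis contains no vertex, slide it to the boundary of its flat strip.

The flat representatives project to concatenations of saddle connections. Let $\Sigma(P)$ be the finite set of saddle connections that occur. Their directions do not depend on the choices made. The directions for $\phi P$ and $\psi P$ are obtained from those for $P$ by applying $M^N$ and $B$, respectively.

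**Lemma 7.** *The set $\Sigma(P)$ spans a subspace of $H_1(X;\mathbb Q)$ of dimension at least $g$.*

*Proof.* The curves of $P$ span a Lagrangian subspace $\Lambda$ of $H_1(R;\mathbb Q)$. Collapsing the complement of the interior of $F$ gives a map $R\to X$. On homology, this is the orthogonal projection onto the symplectic summand $V=H_1(F;\mathbb Q)\cong H_1(X;\mathbb Q)$. The image $\Lambda'$ of $\Lambda$ lies in the span of $\Sigma(P)$.

If $x\in V$ is orthogonal to $\Lambda'$, then it is orthogonal to $\Lambda$. So $x\in\Lambda\cap V\subset\Lambda'$. Thus $\Lambda'$ contains its orthogonal complement in $V$, and $\dim\Lambda'\ge g$. ∎

For each $P$, choose $g$ independent members of $\Sigma(P)$, and let $t(P)$ be a median of their heights. At least $g/2\ge n/4$ of them have height at most $t(P)$, and at least $n/4$ have height at least $t(P)$.

### 6.2. Spun triangulations

Orient $\partial F$. Send each vertex of $\widehat X$ to the forward ideal endpoint of the corresponding boundary line of $\widetilde F$. This map is equivariant and preserves circular order. It turns $\tau_i$ into a decomposition of the interior of $F$ into $2n$ ideal triangles that spiral towards $\partial F$. This is Thurston's spinning construction. Each $\square_e$ becomes an ideal quadrilateral with upper and lower sides. We examine these polygons through their lifts to $\mathbb H^2$.

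We make one exception to the use of geodesic representatives. When $\partial F$ occurs as a pants curve, we represent it by a fixed equidistant curve inside $F$, very close to $\partial F$. This curve is disjoint from the other curves of the decomposition, and it meets each ideal triangle in three arcs cutting off its three corners.

The lifts of the curves of $P$ now meet each of our ideal triangles and quadrilaterals in a locally finite family of disjoint compact arcs, which we call *chords*. Each lift contributes at most one chord, and each chord joins two distinct sides. Here we use the fact that a lift of a closed geodesic other than $\partial F$ cannot share an ideal endpoint with a lift of $\partial F$.

Say that $P$ is *upper at $e$* if some chord joins the upper sides of the ideal quadrilateral of $e$. Define *lower at $e$* in the same way. Since chords are disjoint, $P$ cannot be both.

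**Lemma 8.** *Let $i$ be good. If $t(P)\le i-r$, then $P$ is upper at all but at most $3\delta n$ edges of $\tau_i$. If $t(P)\ge i+r$, then $P$ is lower at all but at most $3\delta n$ edges.*

*Proof.* By Lemma 6, it suffices to prove the following. If a flat representative crosses a lifted edge $\tilde e$ transversely at an interior point, then the corresponding hyperbolic geodesic crosses the spun version of $\tilde e$.

The closed segment $\tilde e$ separates $\widehat X$ into two sides. Geodesics in a CAT(0) space have connected intersection, so the flat representative meets $\tilde e$ only at the crossing point.

For an arc, the two endpoints therefore lie strictly on opposite sides of $\tilde e$. The corresponding boundary lines of $\widetilde F$ lie on opposite sides of the spun edge, as required.

For a closed curve with deck transformation $\gamma$, the axis crosses $\tilde e$ and then $\gamma\tilde e$, once each and with matching coorientations. Hence $\gamma$ maps one side of $\tilde e$ properly into itself. This is a combinatorial property of the lifted triangulation, so it also holds after spinning. The endpoints of the spun edge are not fixed by $\gamma$, since $\gamma$ is not peripheral in $F$. They therefore separate the two fixed points of $\gamma$. ∎

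### 6.3. A pants path gives a play

Fix $i$. In an ideal triangle of $\tau_i$, every chord of $P$ cuts off a corner. Every corner is cut off by some chord, because either $\partial F\in P$ or some curve of $P$ crosses $\partial F$. Removing all the corners cut off by chords leaves a compact hexagon, the *core* of the triangle. Its interior projects into a single pair of pants of $P$. We say that the triangle is *located* in that pair of pants.

**Lemma 9.** *At most two triangles are located in each pair of pants.*

*Proof.* The cores located in a pair of pants $\Pi$ have disjoint interiors. The sides of a core alternate between arcs in $\partial\Pi$ and properly embedded arcs of $\Pi$. The latter are essential, because their lifts join distinct lifts of curves of $P$.

Shrink the cores slightly and double $\Pi$ along its boundary. The cores double to disjoint pairs of pants with essential boundaries in a closed surface of genus two. By Euler characteristic, there are at most two of them. ∎

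**Lemma 10.** *If $i$ is good, $t(P)\le i-r$ and $t(P')\ge i+r$, then $d_R(P,P')>c_1n\log n$.*

*Proof.* Let $P=P_0,\dots,P_L=P'$ be a path. We turn it into a play of genus $h$. The nodes are the pairs of pants, and the half-edges are their cuffs. The tokens are the triangles of $\tau_i$, placed where they are located, together with dummy tokens that fill the remaining sockets. Lemma 9 makes this possible.

Consider the step from $P_s$ to $P_{s+1}$. Let $C=P_s\cap P_{s+1}$, and let $Z$ be the piece of $C$ in which the move takes place. Inside a triangle, the chords of $C$ leave exactly one region that meets all three sides. This region contains the cores for both $P_s$ and $P_{s+1}$. So triangles located outside $Z$ do not change location, and triangles located in $Z$ stay in $Z$.

If $Z$ is a four-holed sphere, the step redistributes cuffs and tokens between two adjacent nodes. Reusing the half-edges of the deleted curve for the new curve, we obtain a move of the game. If $Z$ is a one-holed torus, the state does not change. We then make the identity move on the non-loop edge at that node. In both cases, all triangles located in $Z$ meet.

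Now let $e$ be an edge of $\tau_i$ at which $P_0$ is upper and $P_L$ is lower. We claim that its two adjacent triangles meet.

Choose $s$ such that $P_s$ is upper at $e$ and $P_{s+1}$ is not, and define $C$ and $Z$ as above. No chord of $C$ joins the upper sides of the quadrilateral, because $C\subset P_{s+1}$. None joins the lower sides, because $C\subset P_s$. So every chord of $C$ cuts off a corner of the quadrilateral. Removing these corners leaves a connected central region $K$, disjoint from the lifts of $C$.

A chord of $P_s$ joining the upper sides belongs to the deleted curve, and it lies in $K$. Hence $K$ projects into $Z$.

Each removed corner of the quadrilateral misses at least one side of each of the two triangles. The core of either triangle for $P_s$ meets all three sides of that triangle, and its interior is disjoint from the lifts of $C$. So it cannot lie in a removed corner, and its interior lies in $K$. Both triangles are therefore located in $Z$, and they meet at this step. This proves the claim.

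By Lemma 8, the claim applies to all but at most $6\delta n$ edges. Since $\Gamma_i(X)$ is hard and $h\le(1-\varepsilon)n$, we conclude that $L>c_1n\log n$. ∎

### 6.4. Proof of Proposition 2

Let $P_0,\dots,P_L$ be any path in $\mathcal P(R)$, directed so that $t(P_0)\le t(P_L)$. By (2), the number of good integers $i$ with
$$t(P_0)+r\le i\le t(P_L)-r$$
is at least $\frac12\big(t(P_L)-t(P_0)\big)-r-N$.

For each such $i$, let $s'$ be the first index with $t(P_{s'})\ge i+r$, and let $s$ be the last index before $s'$ with $t(P_s)\le i-r$. Lemma 10 gives $s'-s>c_1n\log n$. For large $n$, there are therefore at least $\frac12c_1n\log n$ indices $0<u<L$ with $|t(P_u)-i|<r$.

A given index $u$ satisfies this inequality for at most $2r$ integers $i$. Counting the pairs $(i,u)$ gives
$$2rL\ \ge\ \tfrac12c_1n\log n\,\Big(\tfrac12\big(t(P_L)-t(P_0)\big)-r-N\Big).$$
Put $c_0=c_1/(8r)$. For all $P,P'\in\mathcal P(R)$, we obtain
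$$d_R(P,P')\ \ge\ c_0\,n\log n\,\big(|t(P)-t(P')|-2r-2N\big).\tag{6}$$

Now fix $P$. The directions occurring in $\Sigma(\phi^kP)$ are $M^{kN}w$, where $w$ ranges over a fixed finite set of rational directions. By (3),
$$t(\phi^kP)=kN+O(1).$$
The directions occurring in $\Sigma(\psi\phi^kP)$ are $BM^{kN}w$. They converge to the direction of $B(1,\lambda)=(1+q\lambda,\lambda)$. Its slope lies strictly between $0$ and $\lambda$, so it is not an eigendirection of $M$. By continuity of the height,
$$t(\psi\phi^kP)=O(1).$$
Both estimates in Proposition 2 now follow from (6). ∎

## 7. Proofs of the main results

We use one standard fact about forgetful maps [ALPS, §3.1]. Cap all boundary components of a surface $Y$ of genus at least two with discs, obtaining a closed surface $R$. Discarding trivial curves and identifying parallel ones sends pants decompositions of $Y$ to pants decompositions of $R$. Decompositions that differ by $m$ disjoint elementary moves are sent to decompositions that differ by at most $m$ disjoint elementary moves.

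### Proof of Theorem A

We may assume $\varepsilon\le\frac12$. Let $Y$ be the piece of genus $h$, and put
$$g=\min\{h-1,\lfloor (G-1)/2\rfloor\},\qquad n=2g-1.$$
Then $g<h$ and $2g<G$. For large $h$ we also have
$$h\le(1-\varepsilon)\min\{2h,G\}\le(1-\varepsilon)(n+3)\le(1-\varepsilon/2)n.$$
Take $X$ and $c_0$ from Proposition 2, applied with $\varepsilon/2$. Embed $F$ in the interior of $Y$, and choose $P\in\mathcal P_Q$. Then $\phi^kP$ and $\psi\phi^kP$ lie in $\mathcal P_Q$. Proposition 1 gives
$$d^{(p)}(\phi^kP,\psi\phi^kP)\le 4kNn^{1/p}+O(1).\tag{7}$$

Restricting to $Y$ and capping its boundary defines a map $\mathcal P_Q\to\mathcal P(R)$, where $R$ is closed of genus $h$. This map commutes with $\phi$ and $\psi$. A step consisting of $m$ disjoint moves is sent to $m'$ disjoint moves, where $m'\le m$ and $m'\le3h-3\le3n$. Thus
$$m^{1/p}\ge \tfrac13\,n^{1/p-1}\,m'.$$
Summing along a path and applying Proposition 2 gives
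$$d_Q^{(p)}(\phi^kP,\psi\phi^kP)\ge \tfrac13c_0\,kNn^{1/p}\log n-O(1).\tag{8}$$
Let $k\to\infty$ in (7) and (8). The distortion is at least $\frac{c_0}{12}\log n\ge\frac{c_0}{12}\log h$. ∎

### Proof of Theorem B

By Theorem A with $\varepsilon=\frac13$, there is an integer $g_1\ge2$ such that a stratum is not convex whenever it has a piece of genus between $g_1$ and $2G/3$. Put $g_0=3g_1$.

Let $Y$ be the given piece, of genus $h\ge g_0$. We may assume $h>2G/3$. Choose a simple closed curve in $Y$ that cuts off a planar subsurface containing exactly those boundary components of $Y$ which come from $Q$. Since $\partial S\subset Y$, this curve bounds a subsurface $Z\subset S$ that contains $Q$, has one boundary component, and has genus $u=G-h$. As $Z$ contains an essential curve, it is not a disc. Hence $1\le u<G/3$.

Let $m$ be the least integer with $mu\ge G/3$. Then $mu<2G/3$. By the classification of surfaces, there are homeomorphisms $f_1,\dots,f_m$ of $S$ for which the subsurfaces $f_j(Z)$ are pairwise disjoint. Put $Q'=\bigcup_jf_j(Q)$.

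If $\mathcal P_Q$ were totally geodesic, then so would be
$$\mathcal P_{Q'}=\bigcap_jf_j(\mathcal P_Q).$$
But the piece of $Q'$ containing $S\setminus\bigcup_jf_j(Z)$ has genus $G-mu$, and
$$g_1\le G/3<G-mu\le2G/3.$$
This contradicts the choice of $g_1$. ∎

### Proof of Corollary C

(1) Every curve has a piece of genus at least $G/2\ge g_0$. Apply Theorem B.

(2) Theorem B applies to a nonseparating curve $\gamma$. So some geodesic has both endpoints in $\mathcal P_\gamma$ and has a vertex $P$ with $\gamma\notin P$. Then $i(P,\gamma)>0$. The powers of the Dehn twist about $\gamma$ fix both endpoints and send $P$ to infinitely many different vertices. They therefore produce infinitely many geodesics with these endpoints.

(3) Take $g$ large, and take $X$ from Proposition 2 with $\varepsilon=\frac14$. For $h>g$, embed $F$ in the closed surface $R_h$ of genus $h$, and put
$$D_h=\limsup_{k\to\infty}\ \frac1k\,d_{R_h}(\phi^kP,\psi\phi^kP).$$
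This number is finite, and it depends neither on $P$ nor on the embedding. Propositions 1 and 2 give $D_{g+1}>D_{2g+1}$. Hence $D_h>D_{h+1}$ for some $h$ with $g<h\le2g$.

Let $\gamma$ be a nonseparating curve in $R_{h+1}$ disjoint from $F$. Cutting along $\gamma$ and capping gives a $1$-Lipschitz map $\mathcal P_\gamma\to\mathcal P(R_h)$ that commutes with $\phi$ and $\psi$. If $\mathcal P_\gamma$ were convex, this would give $D_h\le D_{h+1}$. So it is not convex. Since $g$ can be arbitrarily large, the result follows. ∎

### Proof of Theorem D

Apply Proposition 2 with $\varepsilon=\frac14$ and $h=g+1$. Adding $\partial F$ and a fixed curve outside $F$ gives a $\phi$-equivariant $1$-Lipschitz map $\mathcal P(F)\to\mathcal P(R)$. Hence the stable translation length of $\phi$ on $\mathcal P(F)$ is at least $c_0Nn\log n$.

The map $\phi$ is pseudo-Anosov with stretch factor $\lambda^N$. Its mapping torus is a cover of degree $nN/2$ of the once-punctured torus bundle with monodromy $M^2$. That bundle is the figure-eight knot complement, of volume $2v_{\mathrm{tet}}$, where $v_{\mathrm{tet}}$ is the volume of the regular ideal tetrahedron. So $\operatorname{vol}(M_\phi)=nNv_{\mathrm{tet}}$, which gives the first inequality. The second follows from $\log i(P,\phi^kP)=kN\log\lambda+O(1)$. ∎

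## 8. What remains open

We have not computed $g_0$, and the value given by this proof is very large. The argument says nothing about strata all of whose pieces have small genus. In particular, it does not decide the conjecture for spheres with many holes. We also do not know whether $\log h$ is the true order of the distortion in Theorem A.

## References

[A] J. Aramayona, *Simplicial embeddings between pants graphs*, Geom. Dedicata 144 (2010).

[ALPS] J. Aramayona, C. Lecuire, H. Parlier, K. J. Shackleton, *Convexity of strata in diagonal pants graphs of surfaces*, Publ. Mat. 57 (2013); arXiv:1111.1187.

[APS1] J. Aramayona, H. Parlier, K. J. Shackleton, *Totally geodesic subgraphs of the pants complex*, Math. Res. Lett. 15 (2008); arXiv:math/0608752.

[APS2] J. Aramayona, H. Parlier, K. J. Shackleton, *Constructing convex planes in the pants complex*, Proc. Amer. Math. Soc. 137 (2009); arXiv:math/0702837.

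[ATW] T. Aougab, S. J. Taylor, R. C. H. Webb, *Effective Masur–Minsky distance formulas and applications to hyperbolic 3-manifolds*, preprint.

[BH] M. R. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[B1] J. F. Brock, *The Weil–Petersson metric and volumes of 3-dimensional hyperbolic convex cores*, J. Amer. Math. Soc. 16 (2003), 495–535.

[B2] J. F. Brock, *Weil–Petersson translation distance and volumes of mapping tori*, Comm. Anal. Geom. 11 (2003), 987–999.

[DP] V. Disarlo, H. Parlier, *The geometry of flip graphs and mapping class groups*, Trans. Amer. Math. Soc. 372 (2019).

[E] J. Estévez, *Large flats in the pants graph*, arXiv:1306.3170.

[GPY] L. Guth, H. Parlier, R. Young, *Pants decompositions of random surfaces*, Geom. Funct. Anal. 21 (2011).

[LY] M. Lackenby, M. Yazdi, *Bounds for the number of moves between pants decompositions, and between triangulations*, arXiv:2401.14233.

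[LTZ] M. Li, J. Tromp, L. Zhang, *On the nearest neighbour interchange distance between evolutionary trees*, J. Theoret. Biol. 182 (1996), 463–467.

[MT] Y. N. Minsky, S. J. Taylor, *Fibered faces, veering triangulations, and the arc complex*, Geom. Funct. Anal. 27 (2017).

[STT] D. D. Sleator, R. E. Tarjan, W. P. Thurston, *Short encodings of evolving structures*, SIAM J. Discrete Math. 5 (1992).

[TZ] S. J. Taylor, A. Zupan, *Products of Farey graphs are totally geodesic in the pants graph*, J. Topol. Anal. 8 (2016); arXiv:1307.7268.

[W] S. A. Wolpert, *Geometry of the Weil–Petersson completion of Teichmüller space*, Surveys in Differential Geometry VIII, International Press, 2003.
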